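\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,boxedminipage,enumitem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\sub}{\mathrm{sub}}
\newcommand{\Hess}{\mathrm{Hess}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{Convergence of Hessenberg Shifted QR with the Classical Shifts is Undecidable}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that no algorithm can decide whether the shifted QR iteration, run in exact arithmetic with the Rayleigh, Wilkinson or Francis shift, will ever decouple a given Hessenberg matrix. This holds in a fixed dimension and for every sufficiently small fixed tolerance. It persists when periodic exceptional shifts are added to the single-shift strategies, and when the exceptional shifts of EISPACK are added to the double shift. For Francis shifts of any degree it already holds on matrices with eigenvector condition number at most $3$. In particular, for each of these strategies there is no computable bound on the number of steps taken on the inputs that do decouple.
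\end{abstract}

\tableofcontents

\section{Introduction}

Banks, Garza-Vargas and Srivastava \cite{BGS1,BGS2,BGS3} designed new shifting strategies for which the QR algorithm converges rapidly whenever the eigenvector condition number
$$\kappa_V(H):=\inf_{H=VDV^{-1},\ D\text{ diagonal}}\|V\|\|V^{-1}\|$$
is under control. Their work leaves open the behavior of the strategies that have been in use since the 1960s. These are known to fail on some inputs, but one could still hope for a criterion that says when they succeed, or for a bound on how long success takes, at least on well conditioned matrices. In this paper we show that no effective criterion or bound exists.

Given an $N\times N$ upper Hessenberg matrix $H_0=H$, the iteration is
$$p_t(H_t)=Q_tR_t,\qquad H_{t+1}=Q_t^*H_tQ_t,$$
where the first equation is a QR decomposition and $p_t$ is a monic polynomial. Writing $h_{ij}$ for the entries of $H_t$, we call the following choices of $p_t$ the \emph{classical strategies}.
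\begin{itemize}[leftmargin=3em]
\item[(F$_k$)] The \emph{Francis shift} of degree $k\ge1$: $p_t$ is the characteristic polynomial of the trailing $k\times k$ block. The case $k=1$ is the \emph{Rayleigh shift}.
\item[(W)] The \emph{Wilkinson shift}: $p_t=\lambda-s$, where $s$ is the eigenvalue of the trailing $2\times2$ block nearest to $h_{NN}$.
\item[(X)] Either (F$_1$) or (W), except that every $K$-th step uses the exceptional shift $s=h_{NN}+\beta|h_{N,N-1}|$. Here $K\ge3$ and the rational $\beta\ne0$ are arbitrary; customary values are $K=10$ and $\beta=3/4$.
\item[(E)] The strategy of the EISPACK routine \texttt{hqr} \cite{MPW}, without its iteration limit. This is (F$_2$), except that for $t=10,20$ one takes $p_t=(\lambda-h_{NN})^2-\frac32\omega(\lambda-h_{NN})+\omega^2$ with $\omega=|h_{N,N-1}|+|h_{N-1,N-2}|$.
\end{itemize}
We refer to (F$_1$), (W) and (X) as the \emph{single-shift} strategies. Put $\sub(H):=\min_i|H_{i+1,i}|/\|H\|$. As in \cite{BGS1}, the iteration \emph{$\delta$-decouples} if $\sub(H_t)\le\delta$ for some $t$, at which point the problem can be deflated. We prove the following.

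\begin{theorem}\label{thm:main}
For each classical strategy there are a real matrix $M$ with distinct eigenvalues, a number $\delta_0>0$, and an algorithm with the following guarantee. Given a Turing machine, it outputs a Hessenberg matrix $H$ with real algebraic entries, orthogonally similar to $M$, such that every $p_t(H_t)$ is invertible and
\begin{enumerate}[label=\roman*)]
\item if the machine halts, then $\sub(H_t)\to0$;
\item if it does not halt, then $\sub(H_t)>\delta_0$ for all $t$.
\end{enumerate}
For the strategies \textup{(F$_k$)} one can take $\kappa_V(M)\le3$.
\end{theorem}

All of these inputs have the same dimension, norm, spectrum and $\kappa_V$, and a strategy from \cite{BGS1} decouples every one of them in $O(\log(1/\delta))$ steps. So the difficulty lies entirely in the choice of shifts. Since the iterates of an algebraic matrix can be computed exactly, Theorem \ref{thm:main} has the following consequence.

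\begin{corollary}
Fix a classical strategy and a rational $\delta\in(0,\delta_0]$. It is undecidable whether the iteration $\delta$-decouples a given real algebraic Hessenberg matrix of the size of $M$. Moreover, no computable function of the input bounds the decoupling time of all those inputs that do $\delta$-decouple.
\end{corollary}

The first stage of the proof also shows that periodic exceptional shifts do not restore convergence on almost every real matrix. For (F$_1$) the next statement goes back to Batterson and Smillie \cite{BS}.

\begin{theorem}\label{thm:open}
For each single-shift strategy and infinitely many $n$, there is a nonempty open set of real $n\times n$ Hessenberg matrices on which $\inf_t\sub(H_t)>0$.
\end{theorem}

\subsection{Overview of the Construction and Intermediate Results}

We view the QR algorithm as shifted inverse iteration for an operator $A$ on a Euclidean space. Given the shifts, the motion of the vector depends only on $A$, while the inner product determines which shifts are chosen. We therefore treat the inner product as a feedback law to be designed. The single-shift strategies are handled first, and the others are reduced to (F$_1$).

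\paragraph{An Attracting Cycle ($\mathsf{Cycle}$).} We start from the cyclic permutation of $n$ coordinates, with an inner product for which all shifts vanish, including the exceptional ones. The resulting periodic orbit has one stable and $n-2$ neutral directions. In Section \ref{sec:cycle} we move the shifts away from zero one at a time. Each move stabilizes one more direction, provided it is made to the correct side.

\paragraph{Realizing Vector Fields.} Next we adjoin eigenvalues whose eigenvector components change sign over one period. When these components are small they make the shifts oscillate, and the square of the oscillation changes their growth rates. In Section \ref{sec:realize} we compute this effect exactly. It can be made to produce any vector field $\dot z_j=z_j(r_j+R_j(z))$ with quadratic forms $R_j$, up to an arbitrarily small error.

\paragraph{Simulating a Machine ($\mathsf{Race}$).} A small fixed error would still ruin a long computation. So in Section \ref{sec:race} we build a quadratic map that runs a counter machine \emph{while converging to a fixed point}. The convergence is fast enough to make arbitrary cubic errors harmless.

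\paragraph{The Reduction ($\mathsf{Encode}$).} It then suffices to match finitely many Taylor coefficients exactly, which we do in Section \ref{sec:main} with the implicit function theorem. If the machine runs forever, the iteration stays near a periodic orbit of unreduced matrices. If it halts, the iteration leaves this orbit and one eigenvector component tends to zero, which forces decoupling.

\subsection{Related Work and Discussion}

Parlett \cite{Par68} characterized the convergence of the unshifted Hessenberg iteration, and Wilkinson \cite{Wil} proved that (W) always converges on symmetric tridiagonal matrices. On normal matrices, (F$_1$) and (F$_2$) converge almost always \cite{Par74,Bat}. The closest negative result is that of Batterson and Smillie \cite{BS}, who found open sets of nonconvergence and chaotic behavior for the real Rayleigh quotient iteration. Day \cite{Day} gave $4\times4$ matrices on which the EISPACK strategy fails to converge rapidly. Provable eigensolvers, such as \cite{BGS2,BGS3} and the recent algorithm of Colbrook \cite{Col}, use other shifts or other iterations. We know of no earlier undecidability result for the QR algorithm.

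Simulating machines by dynamical systems is an established subject; see \cite{Moo,AMP,GK}. The replicator equation, a close relative of the map in Section \ref{sec:race}, is Turing complete \cite{AFP}, and stability of polynomial vector fields was recently shown to be undecidable \cite{Kor,SLL}. In those settings the equations can be written down freely, whereas here the iteration is prescribed. Our racing clocks are in the spirit of \cite{AMP,GK} and of the Waterfall Model \cite{Wat}. Stabilizing one eigenvalue at a time is an idea of Fisher and Fuller \cite{FF}, and realizing prescribed jets on a center manifold is a method used by Pol\'a\v{c}ik \cite{Pol} for parabolic equations.

Our results concern exact arithmetic and worst-case inputs. The dimension and $1/\delta_0$ are very large, and we do not claim a failure in double precision. We also do not treat aggressive early deflation, or double shifts combined with infinitely many exceptional shifts. It would be interesting to cover these, and to find the smallest dimension in which undecidability appears.

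\section{Preliminaries}

\subsection{Shifted QR as Inverse Iteration}

Let $A$ be an operator with distinct complex eigenvalues on a real Euclidean space of dimension $N$. A vector $x$ is \emph{cyclic} if all of its coordinates in a fixed eigenbasis are nonzero. In that case let $w_N,\dots,w_1$ be obtained by Gram--Schmidt from $x,Ax,\dots,A^{N-1}x$, and set
$$\Hess(A,x):=\big(\ip{Aw_i}{w_j}\big)_{i,j}.$$
This matrix is upper Hessenberg with positive subdiagonal, and its orthogonal similarity class does not depend on $x$.

\begin{lemma}\label{lem:vector}
Let $H=\Hess(A,x)$.
\begin{enumerate}[label=\roman*)]
\item If $p$ is real and $p(A)$ is invertible, the QR step with polynomial $p$ takes $H$ to $\Hess(A,p(A)^{-1}x)$, up to conjugation by a diagonal matrix of signs.
\item For unit $x$, the product $\prod_iH_{i+1,i}^{\,i}$ is a positive constant times the product of the moduli of the eigencoordinates of $x$.
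\end{enumerate}
\end{lemma}

\begin{proof}
If $p(H)=QR$ then $e_N^TQ^T=R_{NN}e_N^Tp(H)^{-1}$, and $H^T$ is the matrix of $A$. So i) follows from the implicit Q theorem. Both quantities in ii) equal $|\det(x,Ax,\dots,A^{N-1}x)|$.
\end{proof}

Signs affect neither the shifts nor $\sub$. Hence a single-shift strategy is the iteration $x\mapsto(A-s_t(x))^{-1}x$ on projective space, where $s_t$ is a function of the Gram matrix of $x,Ax,A^2x$. We only use $s_t$ near points where it is real and analytic. There, if $A^ix$ is varied by $\dot x_i$, the variation of the shift has the form
\begin{equation}\label{eq:K}
ds_t=\sum_{i,j=0}^2K_t^{ij}\ip{\dot x_i}{A^jx}.
\end{equation}

\subsection{Definitions and Results from the Literature}

\paragraph{Counter Machines.} Our machines have two counters $c_0,c_1\ge0$. A nonhalting state $q$ has an index $k(q)\in\{0,1\}$, increments $\iota_0(q),\iota_1(q)\in\{-1,0,1\}$, and two distinct successors $q^0,q^+$. The machine moves to $q^0$ if $c_{k(q)}=0$ and to $q^+$ otherwise, and then adds the increments of $q$ to the counters. Any two-counter program can be put in this form, with the counters staying nonnegative, by separating tests from decrements and duplicating states.

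\begin{theorem}[Minsky {\cite[Chapter 14]{Min}}]\label{thm:minsky}
There is a two-counter machine $\mathcal U$ such that from any Turing machine one can compute an integer $c$ for which $\mathcal U$ halts on $(c,0)$ if and only if the Turing machine halts.
\end{theorem}

\paragraph{Quadratic Maps.} We need one fact about systems of quadratic equations.

\begin{lemma}[{\cite[Lemma 20.8]{AS}}]\label{lem:agrachev}
Let $\Psi:\R^a\to\R^b$ be a homogeneous quadratic map. Suppose that for every nonzero linear functional $\ell$ on $\R^b$, the form $\ell\circ\Psi$ is negative definite on some subspace of dimension $b$. Then $\Psi$ has a zero at which its derivative is surjective.
\end{lemma}

\paragraph{Algebraic Points.} By the Tarski--Seidenberg theorem, points with algebraic coordinates are dense in any subset of $\R^a$ defined by a first-order formula with real algebraic coefficients. If the set is nonempty, such a point can be computed from the formula \cite{BPR}.

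\subsection{Averaging}

Write $\exp(g)$ for the time-one map of a vector field $g$. The following standard fact is proved in Appendix \ref{app:avg}.

\begin{lemma}[Averaging]\label{lem:avg}
Let $\Phi$ have spectral radius less than $1$, and let
$$T_\eta(Y,Z)=\big(\Phi Y+\eta\,\alpha(Y,Z,\eta),\ Z+\eta^2g(Y,Z)+\eta^3\gamma(Y,Z,\eta)\big),$$
where $\alpha,g,\gamma$ are smooth, and defined on any given compact set once $|\eta|$ is small. As $m\to\infty$, the $m$-th iterate of $T_{1/\sqrt m}$ converges with all its derivatives to $(Y,Z)\mapsto(0,\exp(g(0,\cdot))Z)$, uniformly on compact subsets of the domain of the limit.
\end{lemma}

\section{An Attracting Cycle}\label{sec:cycle}

Fix a single-shift strategy. Let $e_t$, $t\in\mathbb Z/n$, be the standard basis of $\R^n$, and give $\R^n$ the inner product with Gram matrix $G$. We take $n$ large, and odd for (F$_1$), even for (W), and a multiple of $K$ for (X).

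\subsection{A Cycle with Zero Shifts}

Let $A_0e_t=e_{t-1}$. If $s_t(e_t)=0$ for all $t$, the iteration runs through $e_0,e_1,\dots$ periodically. For $u\in\R^{n-1}$, let $f_t(u)$ be the derivative of $s_t$ at $e_t$ in the direction $\sum_{m=1}^{n-1}u_me_{t+m}$. Put
$$b(s):=(1,s,\dots,s^{n-2})\in\R^{n-1}.$$

\begin{lemma}[Zero Shifts]\label{lem:zero}
There is a positive definite $G_0$ for which each $s_t$ is analytic near $e_t$ and:
\begin{enumerate}[label=\roman*)]
\item $s_t(e_t)=0$ for all $t$, and $G\mapsto(s_t(e_t))_t$ is a submersion at $G_0$.
\item For every $t$, the polynomial $\sum_iK_t^{i0}\mu^i$ from \eqref{eq:K} has no nonreal zero.
\item $\big|\prod_t\big(1+f_t(b(0))\big)\big|<1$.
\item The forms $f_0,\dots,f_{n-1}$ have no common nonzero null vector.
\end{enumerate}
For \textup{(F$_1$)}, $G_0$ can be taken arbitrarily close to any matrix that is positive and diagonal apart from one block
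\begin{equation}\label{eq:block}
\begin{pmatrix}3&0&-2\\0&1&0\\-2&0&3\end{pmatrix}
\end{equation}
on three consecutive indices.
\end{lemma}

\begin{proof}
Write $G_{ij}=\nu_i\nu_jC_{ij}$ with $\nu_i>0$ and $C_{ii}=1$. Put $\hat e_i=e_i/\nu_i$ and $\rho_t=C_{t,t-1}$. At $x=e_t$ the last row of the Hessenberg matrix ends with the entries $\frac{\nu_{t-1}}{\nu_t}\big(\sqrt{1-\rho_t^2},\,\rho_t\big)$. So the Rayleigh shift vanishes when $\rho_t=0$, and the exceptional shift vanishes when $\rho_t=-\beta/\sqrt{1+\beta^2}$. We impose these values at steps of those two kinds.

At a Wilkinson step we impose $C_{t,t-2}=\rho_t\rho_{t-1}$. The trailing $2\times2$ block then has eigenvalues $0$ and $\rho_{t-1}\nu_{t-2}/\nu_{t-1}$. We take $\rho_t=\pm\rho$ with sign opposite to that of $\rho_{t-1}$, so that $0$ is strictly the nearer one.

Call the remaining off-diagonal entries of $C$ \emph{free}. We choose $\rho>0$ small, independently of $n$, so that $C$ is strictly diagonally dominant when one free entry has modulus at most $\rho$ and the others vanish.

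Put $x_i=A^ix/\nu_{t-i}$. Locally, $s_t$ is a nonvanishing analytic multiple of
$$E_t=\ip{x_0}{x_1}-\rho_t\|x_0\|\|x_1\|\qquad\text{or}\qquad E_t=\ip{x_0}{x_2}-\frac{\ip{x_0}{x_1}\ip{x_1}{x_2}}{\|x_1\|^2},$$
the second formula applying at Wilkinson steps. Let $g_t=\hat e_{t-1}-\rho_t\hat e_t$ and $k_t=\hat e_t-\rho_t\hat e_{t-1}$. If each $\hat e_i$ is varied by $\dot e_i$, then in the two cases
\begin{align}
dE_t&=\ip{\dot e_t}{g_t}+\ip{\dot e_{t-1}}{k_t},\label{eq:dE1}\\
dE_t&=\ip{\dot e_t-\rho_t\dot e_{t-1}}{g_{t-1}}+\ip{\dot e_{t-2}-\rho_{t-1}\dot e_{t-1}}{k_t}.\label{eq:dE2}
\end{align}

For i), attach to step $t$ the entry $C_{t,t-1}$ in the first case and $C_{t,t-2}$ in the second. If the Wilkinson steps are listed last, the Jacobian of $(E_t)_t$ in these entries is unit triangular. The polynomial in ii) is a nonzero multiple of $\mu/\nu_{t-1}-\rho_t/\nu_t$ or of $\mu^2/\nu_{t-2}-\rho_{t-1}\mu/\nu_{t-1}$.

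The form $f_t(u)$ is a nonzero multiple of $dE_t$ evaluated at
\begin{equation}\label{eq:edot}
\dot e_i=\sum_{m=1}^{n-1}u_m\frac{\nu_{i+m}}{\nu_i}\hat e_{i+m}.
\end{equation}
Fix a step $t$ that is not exceptional. Then $f_t(b(0))$ is affine in $\nu_{t+1}$. Its slope is a fixed nonzero multiple of $C_{t+1,t-1}$ at a Rayleigh step, and of $C_{t+1,t-2}-\rho_{t-1}C_{t+1,t-1}$ at a Wilkinson step. One free entry of modulus at most $\rho$ makes this slope positive, negative or zero as we wish, without changing the constant term. So we can arrange $f_t(b(0))=-1$, which gives iii). For (F$_1$) we have $f_t(b(0))=1+G_{t-1,t+1}/G_{tt}$, so the block \eqref{eq:block} does this.

Finally, iv) asks that some maximal minor of the forms $dE_t$ be nonzero. These minors are rational functions of the $\nu_i$ and the free entries, and in Appendix \ref{app:rank} we check that they do not all vanish identically. Thus iv) holds after an arbitrarily small change of these parameters, which preserves i)--iii).
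\end{proof}

\subsection{Analysis of $\mathsf{Cycle}$}

For small $a\in\R^n$ define
$$A_ae_{t+1}=a_te_{t+1}+e_t,\qquad P(\lambda)=\prod_{t}(\lambda-a_t).$$
Then $P(A_a)=I$, the eigenvalues of $A_a$ are the roots of $P-1$, and $(A_a-a_t)^{-1}e_t=e_{t+1}$. By Lemma \ref{lem:zero} i) there is a smooth family $G(a)$, with $G(0)=G_0$, for which $s_t(e_t)=a_t$ for all $t$. So $e_0,e_1,\dots$ is still a periodic orbit.

Let $P_m$ be the polynomial part of $P(\lambda)/\lambda^m$, and write the lines near $e_t$ as $\big(I+\sum_{m=1}^{n-1}u_mP_m(A_a)\big)e_t$. Let $f_t$ be the derivative of $s_t$ in the coordinates $u$. It depends smoothly on $a$ and agrees with the earlier definition at $a=0$. Since
$$(A_a-a_t)^{-1}=\sum_{m=1}^na_t^{m-1}P_m(A_a)\quad\text{and}\quad P_n=1,$$
the linearization of step $t$ is
\begin{equation}\label{eq:lin}
u\mapsto u+\zeta_tb(a_t),\qquad\zeta_t=f_t(u).
\end{equation}
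Let $\Phi(a)$ be the composition of these maps for $t=0,\dots,n-1$. It preserves $U(a):=\mathrm{span}\{b(a_t):t\in\mathbb Z/n\}$ and acts as the identity modulo $U(a)$.
\bigskip

\noindent\begin{boxedminipage}{\textwidth}
$$\mathsf{Cycle}$$
\textbf{Output:} $a\in\mathbb Q^n$, as close to $0$ as desired\\
\textbf{Ensures:} Two entries of $a$ are zero, the others are distinct and nonzero, and $\Phi(a)$ has spectral radius less than $1$
\begin{enumerate}
\item $a\leftarrow0$
\item \textbf{While} $a$ has at least three zero entries
\begin{enumerate}
\item Let $u$ be the fixed vector of $\Phi(a)$ in $b'(0)+U(a)$, and run \eqref{eq:lin} from $u$ to get $\zeta_0,\dots,\zeta_{n-1}$
\item Pick $t$ with $a_t=0$ and $\zeta_t\neq0$
\item Set $a_t$ to a sufficiently small rational number of sign opposite to $\zeta_t$
\end{enumerate}
\end{enumerate}
\end{boxedminipage}
\bigskip

\begin{proposition}[Guarantees for $\mathsf{Cycle}$]\label{prop:cycle}
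$\mathsf{Cycle}$ is well defined and meets its guarantees.
\end{proposition}

\begin{proof}
We keep $a$ so small that Lemma \ref{lem:zero} iv) continues to hold, and show by induction that $\Phi(a)$ restricted to $U(a)$ has spectral radius less than $1$. At $a=0$ this is Lemma \ref{lem:zero} iii).

Consider one pass through the loop. The vectors $b(0)$, $b'(0)$ and $b(a_i)$ with $a_i\ne0$ number at most $n-1$, so they are independent by the confluent Vandermonde determinant. On $U(a)\oplus\R b'(0)$, the map $\Phi(a)$ has the simple eigenvalue $1$ and all other eigenvalues in the open unit disk. Hence $u$ exists. As $u$ is fixed, $\sum_i\zeta_ib(a_i)=0$, so $\zeta_i=0$ whenever $a_i\neq0$. If all the $\zeta_i$ vanished, $u$ would not move and every $f_i$ would annihilate it, contrary to iv). So $t$ exists.

Now set $a_t=\epsilon$. The new space is $U(a)\oplus\R c_\epsilon$, where $c_\epsilon=(b(\epsilon)-b(0))/\epsilon\to b'(0)$. Using a basis of $U(a)$ together with $c_\epsilon$, the matrix of the new $\Phi$ is continuous at $\epsilon=0$. So exactly one of its eigenvalues is near $1$, and this eigenvalue has a real eigenvector in $c_\epsilon+U(a)$ tending to $u$. Only step $t$ changes the coefficient of $c_\epsilon$, so the eigenvalue is
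$$1+\epsilon(\zeta_t+o(1)).$$
It lies in $(0,1)$ for small $\epsilon$ of the chosen sign, which completes the induction. At the end the $a_t$ take $n-1$ distinct values, so $U(a)=\R^{n-1}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:open}]
The line through $e_0$ is a hyperbolic attracting fixed point of $n$ steps of the iteration, and every $e_t$ is cyclic. So for all nearby operators and starting vectors, the orbit stays close to this cycle forever. Now apply Lemma \ref{lem:vector}.
\end{proof}

\section{Realizing Vector Fields}\label{sec:realize}

Let $\mathcal V_d$ be the real vector space of fields on $\C^d$ of the form
$$\dot z_j=z_j\big(r_j+R_j(z)\big),$$
where $r_j\in\C$ and $R_j$ is a complex-valued quadratic form in the $2d$ real coordinates of $z$.

Given $d$, take $n$ large and let $a$ be a small output of $\mathsf{Cycle}$. Choose distinct roots $\mu_1^0,\dots,\mu_d^0$ of $P+1$ in the upper half plane. On the real space $\R^n\oplus\C^d$ consider
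\begin{equation}\label{eq:A}
A=A_a\oplus\mathrm{diag}(\mu_1,\dots,\mu_d),\qquad\|(w,z)\|^2=w^TG(a)w+2\Re\sum_jz_j\varphi_j(w)+\Lambda|z|^2.
\end{equation}
Here $\mu_j$ is near $\mu_j^0$, the $\varphi_j:\R^n\to\C$ are linear, and the constant $\Lambda$ is large enough to make the form positive definite.

\begin{proposition}[Realization]\label{prop:realize}
Let $\Omega\subset\mathcal V_d$ be bounded and open. For $g\in\Omega$ and large $m$, one can choose $\mu$, $\varphi$ and coordinates $(Y,Z)\in\R^{n-1}\times\C^d$ on the lines near $(e_0,0)$ so that the map $F_{m,g}$ given by $2nm$ steps of the iteration satisfies
$$F_{m,g}(Y,Z)\longrightarrow\big(0,\exp(g)Z\big)\qquad\text{as }m\to\infty.$$
The convergence is in $C^3$, jointly in $(Y,Z,g)$, on compact subsets of the domain of the limit. The coordinate $Z_j$ vanishes exactly when the $\mu_j$-component of the vector does. The data $\varphi$ and $\Lambda$ do not depend on $m$, while $\mu\to\mu^0$ and bounded sets of coordinates shrink to the line through $(e_0,0)$.
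\end{proposition}

\subsection{The Effect of One Step}

Let $\tilde P=P/\lambda$, whose roots are the $n-1$ distinct values of the $a_t$. Let $\mathcal B$ be the real span of the functions $1/(\lambda-a_t)$. Then $\R\oplus\mathcal B$ consists of the quotients by $\tilde P$ of the polynomials of degree less than $n$. Hence a function $\psi$ that commutes with conjugation has a unique interpolant $\Pi\psi\in\R\oplus\mathcal B$ at the $n$ roots of $P-1$. At time $t$ we write the lines near $(e_t,0)$ as
$$x=\Big(e^{\xi(A_a)}e_t,\ \big(e^{\xi(\mu_j)}z_j\big)_j\Big),\qquad\xi\in\mathcal B,\ z\in\C^d.$$
In these coordinates, a change in the shift has no first-order effect on $z$.

\begin{lemma}\label{lem:step}
A step with shift $a_t+\zeta$ acts by
$$\xi'=\xi+\frac{\zeta}{\lambda-a_t}+O(\zeta^2),\qquad z_j'=\frac{z_j}{\mu_j-a_t}\exp\big(\zeta^2\upsilon_t(\mu_j)+O(\zeta^3)\big),$$
with analytic error terms, where $\upsilon_t$ is a rational function satisfying
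$$\upsilon_t(\mu_j^0)=-\frac{\mu_j^0\,\tilde P'(a_t)}{\mu_j^0-a_t}.$$
\end{lemma}

\begin{proof}
We have $(\lambda-a_t-\zeta)^{-1}=(\lambda-a_t)^{-1}e^{\psi(\lambda)}$, where
$$\psi=\frac{\zeta}{\lambda-a_t}+\frac{\zeta^2}{2(\lambda-a_t)^2}+O(\zeta^3).$$
The constant part of $\Pi\psi$ only rescales $x$, and its $\mathcal B$ part is added to $\xi$. What remains multiplies $z_j$ by $\exp((\psi-\Pi\psi)(\mu_j))$. Since $\Pi$ fixes $1/(\lambda-a_t)$, the formulas hold with $\upsilon_t=\frac12(1-\Pi)(\lambda-a_t)^{-2}$.

The function $(\lambda-a_t)\tilde P\upsilon_t$ is a polynomial of degree at most $n$ that vanishes at the roots of $P-1$. Its value at $a_t$ is $\frac12\tilde P'(a_t)$. So it equals $\frac12\tilde P'(a_t)(1-P)$. Now substitute $P(\mu_j^0)=-1$ and $\tilde P(\mu_j^0)=-1/\mu_j^0$.
\end{proof}

\subsection{Prescribing the Oscillation of the Shifts}

Take $\mu=\mu^0$, and identify $\mathcal B$ with $\R^{n-1}$ by $1/(\lambda-a_t)\leftrightarrow b(a_t)$. By \eqref{eq:K} and Lemma \ref{lem:step}, the linearized iteration started from $(\xi_0,z)$ is
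\begin{equation}\label{eq:forced}
\xi_{t+1}=\xi_t+\zeta_tb(a_t),\qquad\zeta_t=f_t(\xi_t)+\Re\sum_j\frac{z_j\,(T_j\varphi_j)_t}{\prod_{0\le i<t}(\mu_j^0-a_i)},
\end{equation}
where $(T_j\varphi)_t=\sum_{i,k}K_t^{ik}(\mu_j^0)^i\varphi(A_a^ke_t)$.

\begin{lemma}\label{lem:response}
Among the $n$-tuples $L=(L_0,\dots,L_{n-1})$ of real linear forms on $\C^d$, there is a subspace $\mathcal L$ of codimension at most $4d$ with the following property. For $L\in\mathcal L$ there are $\varphi$ and a real linear map $W:\C^d\to\mathcal B$, both depending linearly on $L$, such that the solution of \eqref{eq:forced} with $\xi_0=Wz$ satisfies
$$\xi_n=-\xi_0,\qquad\zeta_t=L_t(z)=-\zeta_{t+n}\quad(0\le t<n).$$
\end{lemma}

\begin{proof}
At $a=0$, the component $(T_j\varphi)_t$ involves only $\varphi(e_t),\varphi(e_{t-1}),\varphi(e_{t-2})$, and the first of these has a nonzero coefficient by Lemma \ref{lem:zero} ii). The rows $t=2,\dots,n-1$ show that $T_j$ has complex rank at least $n-2$. This persists for small $a$.

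Given $\zeta\in\R^n$, start the first recursion in \eqref{eq:forced} from $\xi_0=-\frac12\sum_t\zeta_tb(a_t)$, so that $\xi_n=-\xi_0$. Define a matrix $D$ by $(D\zeta)_t=\zeta_t-f_t(\xi_t)$. Write $L_t(z)=\Re\sum_jl_{jt}z_j$ with $l_j\in\C^n$. Then $\zeta_t=L_t(z)$ solves \eqref{eq:forced} for $t<n$ provided
$$(T_j\varphi_j)_t=(Dl_j)_t\prod_{0\le i<t}(\mu_j^0-a_i)\qquad\text{for all }j,t.$$
Solvability imposes at most two complex linear conditions on each $l_j$. The sign change in the second period follows from $P(\mu_j^0)=-1$.
\end{proof}

By Lemma \ref{lem:step}, over two periods this oscillation changes $\log z_j$, to second order, by
$$\Psi(L)_j(z):=2\sum_{t=0}^{n-1}\upsilon_t(\mu_j^0)L_t(z)^2.$$
Thus $\Psi$ is a quadratic map from $\mathcal L$ to the space of tuples $(R_1,\dots,R_d)$, whose real dimension is $2d^2(2d+1)$.

\begin{lemma}\label{lem:onto}
If $n$ is large in terms of $d$, then $\Psi$ has a smooth and bounded right inverse on every ball.
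\end{lemma}

\begin{proof}
Regard each $L_t$ as a vector in $\R^{2d}$. A nonzero functional on the target, applied to $\Psi(L)$, gives
\begin{equation}\label{eq:form}
\sum_t\tilde P'(a_t)\,L_t^TS(a_t)L_t,\qquad S(s)=\Re\sum_j\frac{S_j}{\mu_j^0-s},
\end{equation}
for complex symmetric matrices $S_j$ that are not all zero. Choose a real vector $w$ with $w^TS_jw\neq0$ for some $j$. Then $w^TS(s)w$ is a nonzero real rational function with no real pole and at most $2d-1$ zeros.

Group the roots of $\tilde P$ into $\lfloor(n-1)/2\rfloor$ disjoint pairs of neighbors. The derivative $\tilde P'$ has opposite signs on each pair. On all but $2d-1$ of the pairs, $w^TSw$ has the same nonzero sign at both points. Each such pair supplies a negative direction for \eqref{eq:form}, supported on a single $L_t$. So on $\mathcal L$ the form has negative index at least $\lfloor(n-1)/2\rfloor-6d$.

For large $n$, Lemma \ref{lem:agrachev} and the implicit function theorem give a smooth right inverse near $0$. By homogeneity it can be rescaled to any ball.
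\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:realize}]
Given $g=(r,R)$, take $L$ with $\Psi(L)=R$ from Lemma \ref{lem:onto}, and $\varphi,W$ from Lemma \ref{lem:response}. Put $\eta=1/\sqrt m$, and define $\mu_j$ near $\mu_j^0$ by $P(\mu_j)=-e^{-\eta^2r_j/2}$. Use the coordinates
$$z=\eta Z,\qquad\xi=\eta(Y+WZ).$$
The point $(\xi,z)=0$ is periodic for all values of the parameters. Hence the deviations of the first $2n$ shifts from the $a_t$ are $\eta$ times linear forms in $(Y,Z)$, up to $O(\eta^2)$. At $Y=0$ these forms are $\pm L_t(Z)$. By Lemmas \ref{lem:step} and \ref{lem:response}, the first $2n$ steps therefore act by
$$Y'=\Phi(a)^2Y+O(\eta),\qquad Z_j'=Z_j\exp\Big(\eta^2\big(r_j+\tilde R_j(Y,Z)\big)+O(\eta^3)\Big),$$
where $\tilde R_j$ is quadratic and $\tilde R_j(0,Z)=R_j(Z)$. Each error term is the indicated power of $\eta$ times a smooth function of $(Y,Z,g,\eta)$. Apply Proposition \ref{prop:cycle} and Lemma \ref{lem:avg}, treating $g$ as a further slow variable that does not move.
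\end{proof}

\section{Computing near a Fixed Point}\label{sec:race}

From now on $|\cdot|$ is the maximum norm in real coordinates. For a finite set $J$ with a distinguished element $h$, let
$$\mathcal C_\epsilon:=\{y\in\R^J:y_h>0\text{ and }|y_j|\le\epsilon y_h\text{ for all }j\ne h\}.$$

\begin{proposition}[Guarantees for $\mathsf{Race}$]\label{prop:race}
There are $J\ni h$ and an integer matrix $B$, with $B_{hh}=1$ and $B_{jh}=-1$ for $j\neq h$, such that the quadratic map $\cQ(y)_j=y_j(By)_j$ has the following property. For all $C,r,\epsilon>0$ there is a computable map $c\mapsto y^0\in\mathbb Q^J$ with $0<|y^0|\le r$, such that any sequence starting at $y^0$ and satisfying
\begin{equation}\label{eq:pseudo}
|y^{i+1}-y^i-\cQ(y^i)|\le C|y^i|^3
\end{equation}
for as long as it remains in the ball $|y|\le r$ behaves as follows.
\begin{enumerate}[label=\roman*)]
\item If $\mathcal U$ halts on $(c,0)$, it enters $\mathcal C_\epsilon$ before leaving the ball.
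\item Otherwise it never leaves the ball.
\end{enumerate}
\end{proposition}

We will work with positive vectors. An index with the largest coordinate is said to \emph{lead}, and the \emph{depth} of $j$ is $\log(|y|/y_j)$. The matrix $B$ is built from numbers $\Delta(i,j)$, which give the rate at which the depth of $j$ grows while $i$ leads. When some depth reaches zero, the lead changes hands.
\bigskip

\noindent\begin{boxedminipage}{\textwidth}
$$\mathsf{Race}$$
\textbf{Indices:} The index $h$; four \emph{registers} $\mathsf r_l$, $l\in\mathbb Z/4$; and the \emph{controls} $(q,l)$, for states $q$ of $\mathcal U$ and $l\in\mathbb Z/12$. The \emph{class} of $(q,l)$ is $l\bmod4$.\\
\textbf{Rates:} $\Delta(i,i)=0$, and rates not listed are zero.
\begin{enumerate}
\item Leader $\mathsf r_l$: rate $-1$ on controls of class $l$, and rate $1$ on those of class $l-1$.
\item Leader $(q,l)$ with $q$ nonhalting. Write $l=3t+k$ with $k\in\{0,1,2\}$, and put $\iota_2=0$ and $I=\{3t+3,3t+4,3t+5\}$.
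\begin{enumerate}
\item Rate $-1$ on $\mathsf r_{l+1}$, and rate $128\cdot2^{-\iota_k(q)}$ on $\mathsf r_l$.
\item If $k=k(q)$: rate $4$ on $\{q^+\}\times I$.
\item If $k=2$: rate $1$ on $\{q^+\}\times I$, rate $4$ on $\{q^0\}\times I$, and rate $6$ on $h$ and on the remaining controls.
\end{enumerate}
\item Leader $(q,l)$ with $q$ halting: rate $-1$ on $h$, and rate $1$ on $\mathsf r_l$.
\item Leader $h$: rate $2$ on all other indices.
\end{enumerate}
\textbf{Output:} $B_{jh}=1-\Delta(h,j)$, and $B_{ji}=-\kappa-\Delta(i,j)$ for $i\ne h$, where $\kappa=6\max|\Delta|+5$.
\end{boxedminipage}

\subsection{Removing the Errors}

Let $\ell_j=\log y_j$, $\sigma=\sum_jy_j$, $w=y/\sigma$, and
$$\Theta:=\exp(2\max\ell-\min\ell)\ge|y|.$$
While $\Theta$ is small, \eqref{eq:pseudo} preserves positivity and changes $\ell$ by $\sigma(Bw+O(\Theta))$. Give this step the duration $\sigma$, and interpolate $\ell$ linearly in the resulting time $\tau$. With $w$ and $\Theta$ now computed from $\ell(\tau)$, we obtain
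\begin{equation}\label{eq:ode}
\dot\ell=Bw+O(\Theta).
\end{equation}
Since $\dot\ell$ is bounded, $\sigma$ is bounded below on bounded time intervals, so the steps cannot accumulate at a finite time.

As long as an index other than $h$ leads, we have $w_h\le1/2$. Then
$$\frac{d}{d\tau}\log\Theta\le-\frac\kappa2+\frac12+3\max|\Delta|+O(\Theta)\le-1.$$
Rescaling $y^0$ makes $\Theta(0)$ as small as we like without changing the depths. Hence, until $h$ takes the lead, we may assume that $|y|\le r$ and that the error in \eqref{eq:ode} and its time integral are smaller than any fixed constant.

Call $i\to j$ a \emph{handover} if $\Delta(i,j)<0<\Delta(j,i)$. The next lemma says that each change of leader costs a bounded error in the depths, however long it takes.

\begin{lemma}[One Phase]\label{lem:phase}
There are constants $L_*$ and $C_*$, depending only on $\Delta$, with the following property. Let $i^-\to i\to i^+$ be handovers with $i\neq h$, and suppose that $i^-$ and $i$ are tied for the lead. Measure time from this moment, and put $\bar X_j(\tau)=X_j+\Delta(i,j)\tau$, where the $X_j$ are the current depths. Let $T$ be the zero of $\bar X_{i^+}$. Suppose that for some $L\geq L_*$,
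$$\bar X_j(0)\ge L\ \ (j\ne i,i^-),\qquad\bar X_j(T)\ge L\ \ (j\ne i,i^+),\qquad T\le L^3.$$
Then $i$ leads until it is tied with $i^+$, and at that moment the depth of each $j$ is within $C_*$ of $\bar X_j(T)$.
\end{lemma}

\begin{proof}
Put $X_j(\tau)=\ell_i-\ell_j$. By \eqref{eq:ode},
\begin{equation}\label{eq:depth}
\dot X_j=\sum_kw_k\big(\Delta(k,j)-\Delta(k,i)\big)+O(\Theta)=\Delta(i,j)+O(1-w_i)+O(\Theta).
\end{equation}
Consider the longest interval on which $i$ leads and $\int_0^\tau(1-w_i)\le5$. On it $X_j=\bar X_j+O(1)$, and so $\tau\le T+O(1)$.

For $\tau\le T/2$, the indices other than $i,i^-$ have total weight $O(e^{-L/2})$. The rates are integers and $i^-\to i$ is a handover, so the first expression in \eqref{eq:depth} gives $\dot X_{i^-}\ge1/2$. In the same way, for $\tau\ge T/2$ the indices other than $i,i^+$ have weight $O(e^{-L/2})$, and $\dot X_{i^+}\le-1/2$. Since $w_j\le e^{-X_j}$, it follows that
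$$\int(1-w_i)\le2+2+O(L^3e^{-L/2})<5.$$
So the interval can only end with $X_{i^+}=0$, and this happens at time $T+O(1)$.
\end{proof}

\subsection{Analysis of $\mathsf{Race}$}

\begin{proof}[Proof of Proposition \ref{prop:race}]
Let $q_t$ and $c_0(t),c_1(t)$ be the state and counters of $\mathcal U$ after $t$ steps, and put $c_2=0$. For a large constant $S$ define
$$S_t=S\cdot4^c\cdot128^t,\qquad V_k(t)=2^{-c_k(t)}S_t,\qquad L_t=S\cdot2^c\cdot64^t/300.$$
Then $V_k(t)\ge300L_t$, $S_{t-1}/2\ge1.1L_t$, and $2S_t\le L_t^3$. Step $t$ of the machine will correspond to a \emph{round} with the six leaders
$$\mathsf r_{3t},\ (q_t,3t),\ \mathsf r_{3t+1},\ (q_t,3t+1),\ \mathsf r_{3t+2},\ (q_t,3t+2).$$
Consecutive leaders are related by handovers. We claim that round $t$ begins with $\mathsf r_{3t}$ tied with a nonhalting control $(q,3t-1)$, and that at this moment:
\begin{enumerate}[label=(\alph*)]
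\item For $k=0,1,2$, the depth of $\mathsf r_{3t+k+1}$ is $V_k(t)$, up to a relative error $\sum_{t'\le t}O(1/L_{t'})\le1/100$.
\item The index $h$ and all controls not in the tie have depth in $[S_{t-1}/2,\,7S_{t-1}]$.
\item For $k=0,1,2$, the control $(q_t,3t+k)$ is shallower by at least $S_{t-1}/2$ than every other control in its class.
\end{enumerate}
For $t=0$ we arrange this directly. We give the two tied indices depth $0$, the other registers depth $V_k(0)$, the three controls in (c) depth $S_{-1}$, and all remaining indices depth $2S_{-1}$. From $c$ one can compute a rational $y^0$ with an exact tie, with the other depths correct to within $1$, and with $\Theta(0)$ small.

\paragraph{The order of the leaders.} Suppose the claim holds for $t$ and that $q_t$ is nonhalting. Before its turn, the control $(q_t,3t+k)$ has rate zero, and its rivals have nonnegative rates. So it is the first to reach depth zero under $\mathsf r_{3t+k}$. Up to $O(1)$, this takes a time between $S_{t-1}/2$ and $7S_{t-1}$, and leaves its rivals at depth at least $S_{t-1}/2$. It then leads for a time equal to the depth of $\mathsf r_{3t+k+1}$. Thus in each of the six phases Lemma \ref{lem:phase} applies with $L=L_t$.

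\paragraph{The registers.} While $(q_t,3t+k)$ leads, the register $\mathsf r_{3t+k}=\mathsf r_{3(t+1)+k+1}$ sinks from depth zero to $128\cdot2^{-\iota_k(q_t)}$ times the former depth of $\mathsf r_{3t+k+1}$, up to $O(1)$. This proves (a) for $t+1$.

\paragraph{The controls.} The depth of a control at the end of the round is its \emph{score}, coming from rules 2(b) and 2(c), plus a remainder. The remainder consists of the old depth and the effect of the three register phases. A register phase cannot raise a control by more than its old depth plus $O(1)$, and each class sinks in at most one such phase. So the remainder lies between $-O(1)$ and $14S_{t-1}+O(1)\le0.11S_t$. The same holds for $h$. Up to one percent, the scores are
$$S_t+4V_{k(q_t)}(t)\ \text{ on }\{q_t^+\}\times I,\qquad4S_t\ \text{ on }\{q_t^0\}\times I,\qquad6S_t\ \text{ otherwise}.$$
The first of these is $5S_t$ if the tested counter is zero, and at most $3S_t$ if it is positive. This gives (b) and (c) for $t+1$, with the correct state $q_{t+1}$.

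\paragraph{Conclusion.} If $\mathcal U$ never halts, then $h$ never leads, and ii) follows. If $q_t$ is halting, two applications of Lemma \ref{lem:phase} produce a tie between $i=(q_t,3t)$ and $h$, with all other depths at least $L_t-O(1)$. Follow \eqref{eq:ode} for a further time $2|\log\epsilon|+2$. During it the depths and $\log\Theta$ change by bounded amounts. So if $S$ is large and $\Theta(0)$ is small, the other indices remain negligible, $y$ stays in the ball, and $\ell_h-\ell_i$ grows at rate at least $1/2$. Hence the sequence enters $\mathcal C_\epsilon$.
\end{proof}

\section{The Main Reduction}\label{sec:main}

\subsection{Matching the Quadratic Map Exactly}

We apply Proposition \ref{prop:realize} with the coordinates of $Z$ indexed by $\{0\}\sqcup J$. Let $\cP:\R^J\to\R^J$ be a polynomial map of degree at most $2$, close to $\cQ$. Let $\widehat{\cP}_j(Z)$ be the quadratic form in $\Re Z$ that equals $\cP_j\big((1-\Re Z_i)_{i\in J}\big)$ when $\Re Z_0=1$. Consider the field in $\mathcal V_{|J|+1}$ given by
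$$\dot Z_0=Z_0(1-Z_0^2),\qquad\dot Z_j=-Z_j\big(\widehat{\cP}_j(Z)+\mathrm i\,\Re Z_0\,\Im Z_j\big).$$
Use the coordinates $y_j=1-\Re Z_j$ and $v=\big(Y,\,Z_0-1,\,(\Im Z_j)_{j\in J}\big)$. Denote the maps of Proposition \ref{prop:realize} by $F_{m,\cP}$, and their limit by $F_{\infty,\cP}$.

For every $\cP$ the limit preserves $\{v=0\}$, where it is the time-one map of
$$\dot y_j=(1-y_j)\cP_j(y).$$
Fix $\epsilon\in(0,1)$ so small that $(By)_h\ge y_h/2$ and $(By)_j\le-y_h/2$ on $\mathcal C_\epsilon$, for $j\ne h$. Then $F_{\infty,\cQ}$ has the following properties.
\begin{enumerate}[label=(P\arabic*)]
\item It maps $(y,0)$ to $(y+\cQ(y)+O(|y|^3),\,0)$.
\item At the origin, the derivative of its $v$-component with respect to $v$ is diagonal, with entries $0$, $e^{-2}$ and $e^{-1}$.
\item The point where $v=0$, $y_h=1$ and all other $y_j$ vanish is a hyperbolic sink, since the linearized field there has eigenvalues $-1$ and $-2$. It lies in $\{Z_h=0\}$. It attracts every $(y,0)$ with $y\in\mathcal C_\epsilon$ and $y_h<1$, since along the flow $y_h$ increases to $1$ and the other $|y_j|$ decrease to $0$.
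\end{enumerate}

In the next lemma, vectors are normalized to have $e_0$-coordinate $1$.

\begin{lemma}[Exact Jets]\label{lem:jet}
For all large $m$ there are an operator $A$ as in \eqref{eq:A}, an inner product, and a polynomial map $\Gamma$ of degree $2$ from $\R^J$ to the underlying space, all with algebraic coefficients, such that the map $F$ given by $2nm$ steps satisfies
\begin{equation}\label{eq:jet}
F(\Gamma(y))=\Gamma(y+\cQ(y))+O(|y|^3).
\end{equation}
There are coordinates $(y,v)$ in which $\Gamma(y)=(y,0)+O(|y|^3)$ and in which $F\to F_{\infty,\cQ}$ in $C^3$ on compact sets as $m\to\infty$.
\end{lemma}

\begin{proof}
We first look for $\cP$ and a polynomial map $X$ of degree at most $2$ such that
\begin{equation}\label{eq:ift}
F_{m,\cP}(y,X(y))-\big(y+\cQ(y),\,X(y+\cQ(y))\big)=O(|y|^3).
\end{equation}
This is a square system in the coefficients of $(\cP,X)$. For $m=\infty$ it has the solution $(\cQ,0)$ by (P1). Its Jacobian there is invertible. Indeed, the linearized $v$-equations do not involve the variation of $\cP$. Ordered by degree, they are block triangular in the variation of $X$, with invertible diagonal blocks by (P2). Likewise, the linearized $y$-equations are unit triangular in the variation of $\cP$. The system for finite $m$ converges to this one in $C^1$, so it has solutions tending to $(\cQ,0)$.

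Fix such a solution, and let $\Gamma$ be the second Taylor polynomial of the vector with coordinates $(y,X(y))$. Then \eqref{eq:jet} holds. The shifts are semialgebraic over $\mathbb Q$ and $a$ is rational, so \eqref{eq:jet} is a first-order condition over $\mathbb Q$ on $\mu$, the Gram matrix and the coefficients of $\Gamma$. Replace these by an algebraic solution, keeping the chart fixed. If the replacement is close enough, $F$ changes by at most $1/m$ in $C^3$, and in the chart
$$\Gamma(y)=(y,0)+\chi(y)+O(|y|^3)$$
for a polynomial $\chi$ of degree $2$ that tends to $0$ as $m\to\infty$. Compose the chart with $(y,v)\mapsto(y,v)+\chi(y)$.
\end{proof}

\subsection{Analysis of $\mathsf{Encode}$}

We fix one sufficiently large $m$, specified below. The algebraic data from Lemma \ref{lem:jet} do not depend on the input and can be built into the reduction.
\bigskip

\noindent\begin{boxedminipage}{\textwidth}
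$$\mathsf{Encode}$$
\textbf{Input:} A Turing machine\\
\textbf{Global Data:} $A$, the inner product, and $\Gamma$\\
\textbf{Output:} A Hessenberg matrix $H$\\
\textbf{Ensures:} Statements i) and ii) of Theorem \ref{thm:main}
\begin{enumerate}
\item Compute $c$ from Theorem \ref{thm:minsky}, and $y^0$ from Proposition \ref{prop:race}
\item $x\leftarrow\Gamma(y^0)$
\item $H\leftarrow\Hess(A,x)$
\end{enumerate}
\end{boxedminipage}
\bigskip

\begin{proposition}[Guarantees for $\mathsf{Encode}$]\label{prop:encode}
For every single-shift strategy, the constants can be chosen so that $\mathsf{Encode}$ meets its guarantees.
\end{proposition}

\begin{proof}
Write $(y',v')=F(y,v)$. By Lemma \ref{lem:jet}, (P1), (P2) and Taylor's theorem, there are $C_0$ and a small $r_0$, both independent of $m$, such that for $|y|,|v|\le r_0$
\begin{equation}\label{eq:local}
|y'-y-\cQ(y)|\le C_0(|y|^3+|v|),\qquad|v'|\le0.4|v|+\epsilon'|y|^3.
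\end{equation}
Here $\epsilon'\in(0,1)$ may be any fixed number once $m$ is large, because the limit map preserves $\{v=0\}$. After shrinking $r_0$, the inequality $|v|\le|y|^2$ implies $|y'|\ge0.95|y|$. Consequently, for $|y|\le r_0$, the inequality $|v|\le\epsilon'|y|^2$ is preserved by $F$. When it holds, so is $|v|\le C'|y|^3$, for any $C'\ge3$.

\paragraph{Escape along the cone.} Choose $r_1\le r_0/2$ and $\epsilon'$ with $C_0(r_1+\epsilon')\le\epsilon/8$. Suppose that $y\in\mathcal C_\epsilon$, $y_h\le r_1$ and $|v|\le\epsilon'|y|^2$. Then \eqref{eq:local} gives
$$y_h'\ge y_h+y_h^2/4,\qquad|y_j'|\le|y_j|+\epsilon y_h^2/8\le\epsilon y_h'\quad(j\ne h).$$
So the orbit stays in the cone until it comes within $\epsilon'$ of the compact set
$$\{(y,0):y\in\mathcal C_\epsilon,\ r_1\le y_h\le2r_1\}.$$
By (P3) this set lies in the basin of a hyperbolic sink of $F_{\infty,\cQ}$. Hence, if $\epsilon'$ is small and $m$ is large, its $\epsilon'$-neighborhood lies in the basin of a nearby sink of $F$. We now fix $\epsilon'$ and $m$. The vectors with zero $\mu_h$-component form a closed invariant set that meets this basin, so the sink belongs to that set. Therefore the $\mu_h$-component of our orbit tends to zero.

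\paragraph{Running the machine.} The vector $\Gamma(y^0)$ has coordinates $(y^0,0)+O(|y^0|^3)$. So for small $y^0$ it satisfies $|v|\le C'|y|^3$, with a fixed $C'\ge3$. Choose a small $r\le r_1$ with $2C'r\le\epsilon'$. Then both inequalities on $v$ hold while $|y|\le r$. By \eqref{eq:local}, the $y$-coordinates satisfy \eqref{eq:pseudo} for a fixed $C$, the initial discrepancy being absorbed in the first step. We use Proposition \ref{prop:race} with these $C,r,\epsilon$.

If the machine halts, the orbit enters the cone, and by the above its $\mu_h$-component tends to zero. If it does not halt, the orbit stays in $\{|y|,|v|\le r_0\}$. This is a compact set of cyclic vectors, since all $Z_j$ are near $1$ there and $e^{\xi(A_a)}e_0$ is cyclic for $A_a$.

In both cases all shifts are near $0$, while the eigenvalues are near the unit circle. So every step is invertible, and the eigencoordinates change only by bounded factors during the $2nm$ steps that make up $F$. Lemma \ref{lem:vector} now gives i) and ii), with $\delta_0$ independent of the input.
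\end{proof}

\subsection{Higher Degree Shifts and Proof of the Main Result}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Proposition \ref{prop:encode} covers the single-shift strategies, since all matrices $\Hess(A,x)$ are orthogonally similar. It remains to treat (F$_k$) and (E), and to bound $\kappa_V$.

\paragraph{Conditioning.} For (F$_1$), take $G_0$ close to the identity matrix with one block replaced by \eqref{eq:block}. That matrix has eigenvalues $1$ and $5$. Take $a$ small and $\Lambda$ large. After rescaling $z$, the Gram matrix in \eqref{eq:A} is then close to $G_0\oplus I$. In the standard inner product, $A$ has an eigenbasis that is close to orthonormal, because $A_0$ is orthogonal with simple eigenvalues. Thus $\kappa_V$ is at most $\sqrt5$ plus an arbitrarily small amount.

\paragraph{The strategy (F$_k$).} Take $A$ and $x$ as constructed for (F$_1$). On the orthogonal sum of $k$ copies of the space define
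$$\hat A(x_0,\dots,x_{k-1})=(Ax_{k-1},x_0,\dots,x_{k-2}),\qquad\hat x=(x,0,\dots,0).$$
The vectors $\hat x,\dots,\hat A^{k-1}\hat x$ are orthogonal, and $\hat A^k\hat x=(Ax,0,\dots,0)$. So the compression of $\hat A$ to their span has characteristic polynomial $\lambda^k-s$, where $s$ is the Rayleigh quotient of $x$. The Francis step therefore sends $\hat x$ to $((A-s)^{-1}x,0,\dots,0)$, and (F$_k$) reproduces (F$_1$) exactly.

The eigenvalues of $\hat A$ are the $k$-th roots of those of $A$, and the eigencoordinates of $\hat x$ are fixed nonzero multiples of those of $x$. So i) and ii) carry over by Lemma \ref{lem:vector}. Diagonalizing $A$ in each copy splits $\hat A$ into weighted $k$-cycles whose weights have modulus close to $1$. Hence $\kappa_V(\hat A)\le3$.

\paragraph{The strategy (E).} This agrees with (F$_2$) from time $21$ on, so it suffices to find a vector that the first $21$ steps carry to $\hat x$. Fix a small rational $\theta>0$. In Lemma \ref{lem:zero} use a diagonal part with $\|e_{-i}\|=\theta^{2i}$ for $0\le i\le23$, placing the block \eqref{eq:block} elsewhere. In the construction of $\hat A$ for $k=2$, multiply the norm of the second copy by $\theta$. This does not change the polynomial $\lambda^2-s$.

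For the unperturbed data, the vectors $\hat A^i\hat x$ with $i\le46$ are orthogonal and have norms $\theta^i$. Our actual data can be taken arbitrarily close to these, uniformly in the input. So we may assume that
$$\|\hat Aw\|\le2\theta\|w\|\quad\text{for all }w\in\mathrm{span}\{\hat A^i\hat x:0\le i\le44\}.$$

Let $\mathcal K$ be the set of real monic quadratics whose other two coefficients have modulus at most $1/10$. Their roots have modulus less than $1/2$, so they are not eigenvalues of $\hat A$. Put $x_{21}=\hat x$, and suppose that $x_{t+1}$ has been obtained from $\hat x$ by applying $20-t$ such polynomials in $\hat A$. For $p\in\mathcal K$, the trailing $3\times3$ block of $\Hess(\hat A,p(\hat A)x_{t+1})$ has norm at most $2\theta$. For small $\theta$, the polynomial that (E) chooses for this matrix at time $t$ therefore lies in $\mathcal K$, and it depends continuously on $p$.

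By Brouwer's theorem this self-map of $\mathcal K$ has a fixed point $p$, and an algebraic fixed point can be computed. Step $t$ then takes $x_t:=p(\hat A)x_{t+1}$ to $x_{t+1}$. We output $\Hess(\hat A,x_0)$. The vectors $x_0,\dots,x_{21}$ lie in a fixed compact set of cyclic vectors, so i) and ii) hold after decreasing $\delta_0$.
\end{proof}

\appendix

\section{The Rank Condition}\label{app:rank}

To complete the proof of Lemma \ref{lem:zero}, we exhibit values of the $\nu_i$ and of the free entries for which the forms $dE_t$, evaluated at \eqref{eq:edot}, have rank $n-1$. This is an algebraic statement, so the matrix we use need not be positive definite.

\paragraph{The strategy (F$_1$).} Put $S=A_0^TG+GA_0$. The zero-shift conditions say that $S$ has zero diagonal, and $dE_t$ is a nonzero multiple of $\sum_mu_mS_{t,t+m}$. Since $n$ is odd, no two eigenvalues of $A_0$ sum to zero, so $G\mapsto S$ is a bijection of the symmetric matrices. Take $S_{0t}=S_{t0}=1$ for $t\ne0$, and all other entries zero. Then the form with index $t\neq0$ is $u_{n-t}$. So the rank is $n-1$ for generic $G$ in the linear space defined by the zero-shift conditions.

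\medskip
For the other strategies, substitute $v_i=u_{n-i}/\nu_i$ for $1\le i\le n-1$, put $v_0=0$, and let $\nu_0\to\infty$. Then $\dot e_i/\nu_0\to v_i\hat e_0$. So it suffices to prove full rank for \eqref{eq:dE1} and \eqref{eq:dE2} with $\dot e_i=v_i\hat e_0$. Writing $c_i=C_{0i}$ and $\pi_j=c_{j-1}-\rho_jc_j$, these forms become
\begin{align*}
&v_t\pi_t+v_{t-1}(c_t-\rho_tc_{t-1})&&\text{at Rayleigh and exceptional steps},\\
&(v_t-\rho_tv_{t-1})\pi_{t-1}+(v_{t-2}-\rho_{t-1}v_{t-1})(c_t-\rho_tc_{t-1})&&\text{at Wilkinson steps}.
\end{align*}

\paragraph{The strategy (X).} Rotate the labels so that step $1$ is exceptional. The forms with $t=1,\dots,n-1$ are then triangular, with diagonal entries $\pi_t$ or $\pi_{t-1}$. We have $\pi_1=1-\rho_1^2\neq0$ and $\pi_2=\rho_1(1-\rho_2^2)\ne0$. For $3\le j\le n-1$, $\pi_j$ is a nonconstant affine function of the free entries, with one exception: $j=n-1$ when the ordinary steps are Wilkinson steps. In that case $\pi_{n-1}$ is not a diagonal entry, because $K\ge3$ implies that step $n-1$ is not exceptional. So generically no diagonal entry vanishes.

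\paragraph{The strategy (W).} Put $\alpha=\rho_{n-1}$. The constraints give $c_{n-1}=\rho_0$ and $c_{n-2}=\alpha\rho_0$. Choose $c_i=\rho_1\cdots\rho_i$ for $i\le n-3$, and suppose that all the forms vanish at $v$.

For $2\le t\le n-3$ the second term of the form is zero and $\pi_{t-1}\ne0$. So $v_i=\gamma c_i$ for $1\le i\le n-3$ and some scalar $\gamma$. The form with $t=n-2$ gives $v_{n-2}=\gamma(2\rho_{n-2}c_{n-3}-\alpha\rho_0)$. Since $|c_{n-3}|=\rho^{n-3}\to0$, the form with $t=n-1$ gives
$$v_{n-1}=\gamma\big(\rho_0(1-2\alpha^2)+o(1)\big)\qquad\text{as }n\to\infty.$$
Finally, the form with $t=0$ equals
$$(v_{n-2}-\alpha v_{n-1})(1-\rho_0^2)=\gamma\big(-2\alpha\rho_0(1-\rho^2)^2+o(1)\big).$$
For large $n$ this forces $\gamma=0$, and hence $v=0$. \qed

\section{Averaging}\label{app:avg}

\begin{proof}[Proof of Lemma \ref{lem:avg}]
Choose a norm in which $\|\Phi\|=\theta<1$, and let $(Y_i,Z_i)$ be an orbit of $T_\eta$, with $\eta=1/\sqrt m$. As long as $Z_i$ stays in a fixed compact neighborhood of the relevant flow lines, we have $|Y_i|\le\theta^i|Y_0|+O(\eta)$. Hence $Z_i$ follows Euler's scheme for $g(0,\cdot)$ with step $1/m$, up to errors whose total over $m$ steps is
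$$\eta^2\sum_{i<m}O(|Y_i|+\eta)=O(\eta).$$
By Gronwall's inequality, $Z_i$ stays within $O(\eta)$ of the flow line for $i\le m$. In particular it does not leave the neighborhood. This proves uniform convergence.

The tangent map of $T_\eta$ has the same form as $T_\eta$, with fast variables $(Y,dY)$, slow variables $(Z,dZ)$ and matrix $\Phi\oplus\Phi$. Its limiting field is the variational equation of $g(0,\cdot)$. Convergence of all derivatives follows by induction.
\end{proof}

\end{document}
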